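\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\pl}{\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title{Uniqueness of the Luneburg lens}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A gradient-index lens is called perfect if it brings every parallel beam of rays to a point focus. Luneburg constructed such lenses assuming spherical symmetry. We prove that this symmetry is forced: in every dimension $d\ge2$, a perfect convex lens that is isotropic, traps no light and has refractive index $1$ on its surface is one of Luneburg's lenses. The shape of the lens, the position of the foci and the travel times are not prescribed.
\end{abstract}

\section{Introduction}

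In 1944 Luneburg \cite{Lun} described a ball with variable refractive index that focuses parallel light without aberration, from whichever direction the light comes. The best known example is the unit ball with index $\sqrt{2-|x|^2}$, whose foci lie on its surface. Such lenses are used as antennas and radar reflectors. Morgan \cite{Mor} found further spherically symmetric solutions, with an outer shell, and the symmetric theory is developed in \cite{TH,ST}. All these works reduce the problem to Abel's integral equation by assuming the symmetry from the start.

Perfect imaging does not require spherical symmetry in general, as the Lissajous lens \cite{DDT} shows. There are also flattened versions of the Luneburg lens with a wide, but not full, field of view \cite{KS}. So it is natural to ask whether a lens that is not spherically symmetric can focus \emph{all} parallel beams. To our knowledge this question has not been answered.

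It resembles the boundary and lens rigidity problems, where one recovers a metric on a given domain from the travel times of its geodesics. These problems are solved within a conformal class when geodesics minimize length \cite{Mu,Cr}, for simple surfaces \cite{PU}, and for strictly convexly foliated manifolds of dimension at least three \cite{SUV}. In our question, however, neither the domain, nor the outgoing rays, nor the travel times are given. Moreover, the surface of a perfect lens turns out to be totally geodesic, so the theorems that need a strictly convex boundary do not apply to it.

We show that the answer is negative for lenses in the sense of Definition~\ref{d lens} below. First, the foci of a perfect lens fill an ellipsoid, and the scattering is given by an explicit map. Second, the ellipsoid and the surface of the lens are concentric spheres. Third, the refractive index is Luneburg's.

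Several ingredients are classical. The use of a characteristic function to show that sharply imaged surfaces are very special goes back to T.~Smith, Boegehold and Herzberger (see \cite[\S4.2]{BW}). The map in Theorem~\ref{t scatt} is, up to signs, the skew hodograph map of the ellipsoidal billiard \cite{MV}. In the plane we use the Pestov identity \cite{PSU} and Darboux's separation of variables. The last step integrates lengths over all rays and compares the result with the phase volume. This is Croke's argument for conformal metrics \cite{Cr}; a comparison of the same kind rules out invisible mirror bodies in \cite{PR}.

Our proof does not cover anisotropic media, or lenses in which some light is trapped. We do not know whether a non-spherical perfect lens exists in these wider classes.

Here are the precise definitions. Throughout, $d\ge2$ and smooth means $C^\infty$.

\begin{definition}\label{d lens}
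\rm A {\it lens} is a convex body $K\subset\R^d$, with smooth boundary of positive curvature, together with a positive function $n$ that is smooth on $K$ up to the boundary and equals $1$ on $\pl K$. Outside $K$ we put $n=1$. {\it Rays} are geodesics of the metric $g=n^2|dx|^2$; they cross $\pl K$ without change of direction. We require that the lens {\it traps no light}: every ray through an interior point of $K$, followed in either direction, reaches $\pl K$ and does so transversally.
\end{definition}

Let $\LL$ be the connected manifold of oriented lines that meet the interior of $K$. A ray arriving along $l\in\LL$ with direction $v\in S^{d-1}$ enters $K$ at a point $x$, travels an optical length $\tau=\int n\,ds$, and leaves at a point $x'$ along a line $S(l)\in\LL$ with direction $w$. The map $S$ is a diffeomorphism of $\LL$. The part of a ray between $x$ and $x'$ is called a {\it chord}.

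\begin{definition}\label{d perfect}
\rm A lens is {\it perfect} if for each $v\in S^{d-1}$ there is a point $P(v)$ through which every ray entering the lens with direction $v$ passes, at or after its exit. No regularity of the map $P$ is assumed.
\end{definition}

\begin{definition}\label{d Lun}
\rm Let $f\ge1$ and $\delta=\arcsin(1/f)$. The function
$$
\Theta(L)=2\arccos L+\arcsin(L/f),\qquad 0\le L\le1,
$$
decreases from $\pi$ to $\delta$. The {\it Luneburg lens of focal distance $f$} is the unit ball with index $n_f=\rho(r)/r$, where $r=|x|$ and $\rho$ is defined by
$$
-\log r=\frac1\pi\int_\rho^1\frac{\Theta(L)\,dL}{\sqrt{L^2-\rho^2}} .
$$
\end{definition}

Luneburg's result \cite[\S29]{Lun} is the following. The function $\rho$ increases from $0$ to $1$, and a ray arriving at distance $L\in(0,1)$ from the center sweeps out, inside the ball, the polar angle
\begin{equation}\label{Abel}
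2\int_{\rho(r)>L}\frac{L\,dr}{r\sqrt{\rho^2-L^2}}=\Theta(L).
\end{equation}
Consequently the lens is perfect, with $P(v)=fv$. These lenses have the smoothness required in Definition~\ref{d lens}. Indeed, $n_1=\sqrt{2-r^2}$. For $f>1$ one has $\log n_f=z\,h(z^2)$, where $z=\sqrt{1-\rho^2}$ and $h$ is smooth and positive, and $z$ is a smooth function of $r^2=(1-z^2)n_f^{-2}$ on $[0,1]$.

In section~2 we find the scattering map of a perfect lens. In section~3 we prove that the lens is a ball, and in section~4 that its index is $n_f$.

\section{Scattering by a perfect lens}

Let $A$ be an invertible symmetric matrix and let $E=A(S^{d-1})$. Take an oriented line with direction $v$ that meets the ellipsoid $E$, and write its first point on $E$ as $-Aw$, $w\in S^{d-1}$. Let $\sigma$ send it to the line through $Av$ with direction $w$.

The vector $A^{-1}v$ is an outer normal to $E$ at $Av$. Hence the condition that $-Aw$ is the first point of the original line on $E$, and the condition that $Av$ is the last point of the new line on $E$, are both equivalent to
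\begin{equation}\label{sign}
A^{-1}v\cdot w\ge0 .
\end{equation}
Therefore $\sigma$ is a homeomorphism of the compact set of oriented lines that meet $E$.

When we take limits of chords, or speak of the geodesic flow near $\pl K$, we use an arbitrary smooth extension of $g|_K$ to a neighborhood of $K$.

\begin{theorem}\label{t scatt}
For a perfect lens there are a choice of the origin and an invertible symmetric matrix $A$ such that

(a) $P(v)=Av$, and for some constant $C$
\begin{equation}\label{time}
\tau=w\cdot x'-v\cdot x-Av\cdot w+C;
\end{equation}

(b) $K$ lies in the solid ellipsoid bounded by $E$, and $S=\sigma|_\LL$;

(c) $\pl K$ is totally geodesic for $g$;

(d) if lines of $\LL$ tend to a line $l$ tangent to $K$, their chords tend to a geodesic arc of $\pl K$, of some length $\tau_*\ge0$, whose tangent lines at the endpoints are $l$ and $\sigma(l)$. The Jacobi field $Y_0$ along this arc that is normal to $\pl K$, with $Y_0(0)=0$ and $Y_0'(0)=1$, has no zeros on $(0,\tau_*)$.
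\end{theorem}

\begin{proof}
The main point is that rays are reversible. The reversed ray arrives with direction $-w$, so the incoming line $l$ passes through $P(-w)$, just as the outgoing line passes through $P(v)$.

(a) For fixed $v$, the map $S$ immerses the $(d-1)$-dimensional family of lines with direction $v$ into the family of lines through $P(v)$, and the latter is parametrized by $w$. Hence $(v,w)$ are local coordinates on $\LL$. The map $P$ is smooth, because $P(v)$ is the intersection of two non-parallel outgoing lines that can be chosen to depend smoothly on $v$.

The first variation formula gives $d\tau=w\cdot dx'-v\cdot dx$. Put $T=\tau+v\cdot x-w\cdot x'$. Since $v\cdot dv=w\cdot dw=0$, we get
\begin{equation}\label{dT}
dT=x\cdot dv-x'\cdot dw=P(-w)\cdot dv-P(v)\cdot dw .
\end{equation}
On a small product neighborhood this means that
\begin{equation}\label{biaffine}
T(v,w)=-P(v)\cdot w+\alpha(v)=P(-w)\cdot v+\tilde\alpha(w)
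\end{equation}
for some functions $\alpha,\tilde\alpha$. Fix $d+1$ affinely independent values $w_i$ of $w$. By the first expression, the components of $P$ are linear combinations of the functions $T(\cdot,w_i)$. By the second, these functions are affine in $v$. Thus $P$ is locally the restriction of an affine map of $\R^d$. An affine map is determined by its values on any open piece of the sphere, and the sphere is connected. So after moving the origin we have $P(v)=Av$ for all $v$.

Now (\ref{biaffine}) gives $(A-A^T)(v_1-v_2)\cdot(w_1-w_2)=0$ for $v_i$ and $w_i$ in open subsets of the sphere. Such differences span $\R^d$, so $A=A^T$. Then (\ref{dT}) reads $dT=-d(Av\cdot w)$, which is (\ref{time}).

The line with coordinates $(v,w)$ has direction $v$ and passes through $-Aw$. Since these are coordinates, $A$ is injective on $w^\perp$. Every $w$ occurs, so $A$ is invertible.

(b) Every line of $\LL$ meets $E$, whereas every point outside the solid ellipsoid lies on a line that misses $E$. This proves the inclusion. The outgoing line passes through interior points of $K$ before it reaches $Av$, so $Av$ is its last point on $E$. Hence (\ref{sign}) holds and $S=\sigma|_\LL$. In particular, $\sigma$ permutes the lines tangent to $K$.

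(c) Let ${\rm II}$ be the second fundamental form of $\pl K$ for $g$, with the sign for which it is positive on a Euclidean ball. Suppose that ${\rm II}(v,v)<0$ for a unit tangent vector $v$. Then the geodesic with velocity $v$ lies in the interior of $K$ for small non-zero times and reaches $\pl K$ tangentially, contrary to Definition~\ref{d lens}.

Suppose that ${\rm II}(v,v)>0$, and let $l$ be the corresponding tangent line. The chords of lines tending to $l$ then have lengths tending to zero, so $\sigma(l)=l$ and $w=v$. Thus $l$ contains $-Av$ and $Av$, and therefore the origin. The same holds for all nearby tangent lines. This is impossible, since $\pl K$ has positive curvature. Hence ${\rm II}=0$.

(d) By (\ref{time}) and (b), the lengths of the chords have a limit $\tau_*$. By (c), the limiting geodesic stays in $\pl K$. This proves the first assertion.

Let $y_j(t)\ge0$ be the $g$-distance to $\pl K$ along the $j$th chord, so that $y_j(0)=0$ and $y_j'(0)>0$. Since ${\rm II}=0$, the geodesic equation in Fermi coordinates has the form $y_j''+q_j(t)y_j=0$. Here $q_j$ converges to the sectional curvature of the plane spanned by the velocity of the limiting arc and the normal to $\pl K$. Hence $y_j/y_j'(0)\to Y_0$, and $Y_0\ge0$ on $[0,\tau_*]$. The zeros of $Y_0$ are simple, so there are none on $(0,\tau_*)$.
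\end{proof}

\section{Non-existence of non-spherical perfect lenses}

\begin{theorem}\label{t ball}
A perfect lens is a ball centered at the origin chosen in Theorem~\ref{t scatt}. If its radius is normalized to $1$, then $P(v)=fv$ for a constant $f\ge1$.
\end{theorem}

\begin{proof}
For $d\ge3$ it is enough to look at the rays that graze the lens. In the plane these rays only show that the lens is an ellipse confocal with $E$. We then prove that its metric separates in elliptic coordinates, and get a contradiction from the rays that pass between the foci of the ellipse.

\medskip
{\it The case $d\ge3$.} The second fundamental forms of $\pl K$ for two conformal metrics differ by a multiple of the first fundamental form. By Theorem~\ref{t scatt}(c), every point of $\pl K$ is therefore umbilic in $\R^d$. So $K$ is a ball; let $z$ be its center.

Geodesics of $\pl K$ are great circles. By Theorem~\ref{t scatt}(d), the vector $Av-z$ lies in the span of $v$ and $x-z$, for every $x\in\pl K$ with $x-z\perp v$. As $d\ge3$, it follows that $Av-z$ is parallel to $v$. Applying this to $v$ and $-v$, we see that $z$ is parallel to every $v$. So $z=0$, and $A=f\cdot{\rm Id}$ for some $f\ne0$.

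If $f<0$, then $\sigma$ reverses each line through the origin. The corresponding chord $\gamma$ would satisfy $\gamma(t)=\gamma(\tau-t)$, and its velocity would vanish at $t=\tau/2$. Hence $f>0$, and $f\ge1$ by Theorem~\ref{t scatt}(b).

\medskip
{\it The case $d=2$. Step 1: the deflection.} Fix $v$. Label the lines of the beam by their signed distance $s\in(s_-,s_+)$ from the origin, increasing to the left of $v$. Let $\Delta(s)$ be the total angle, counted counterclockwise, through which the ray turns. Since $(v,w)$ are coordinates, $\Delta'\ne0$. By Theorem~\ref{t scatt}(d), $\Delta$ extends continuously to the endpoints. The limiting arc runs clockwise for $s_+$ and counterclockwise for $s_-$, so $\Delta(s_+)\le0\le\Delta(s_-)$. All outgoing directions point from $K$ towards $P(v)$, and so lie in a half-circle. It follows that
\begin{equation}\label{turn}
\Delta'<0,\qquad |\Delta|\le\pi .
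\end{equation}
Also $\Delta$ vanishes somewhere on $[s_-,s_+]$. There $w=v$, and (\ref{sign}) gives $A^{-1}v\cdot v\ge0$. So $A$ is positive definite, and we may take $A={\rm diag}(a,b)$ with $a\ge b>0$. Put $e=\sqrt{a^2-b^2}$.

\medskip
{\it Step 2: the lens is a confocal ellipse.} Write $x\wedge p=x_1p_2-x_2p_1$, and let
$$
I(x,p)=(x\wedge p)^2+e^2p_1^2 .
$$
For $|p|=1$ this is a function of the line through $x$ with direction $p$. It is the integral of the billiard in $E$, and its level sets consist of the tangent lines to conics confocal with $E$. Denote rotation by $\pi/2$ by $\perp$. On the line through $-Aw$ with direction $v$ we have
$$
a^2-I=|Av^\perp|^2-(Av^\perp\cdot w)^2=(Av^\perp\cdot w^\perp)^2 .
$$
This is symmetric in $v$ and $w$, so $\sigma$ preserves $I$.

Consider an orbit $l_j=\sigma^j(l)$ of lines transversal to $E$, with directions $v_j$. The line $l_j$ runs from $-Av_{j+1}$ to $Av_{j-1}$. Hence $v_j+v_{j+2}$ is a non-zero multiple of $A^{-1}v_{j+1}$, which is normal to $E$ at $-Av_{j+1}$. This says that the centrally symmetric image of $l_{j+2}$ is reflected by $E$ into $l_j$. So $\sigma^4=B^{-2}$, where $B$ is the billiard map of $E$.

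Suppose that $I$ is not constant on the set of oriented lines tangent to $K$. This set consists of two smooth circles, on which $I$ takes the same values. By Sard's theorem the range of $I$ on it contains an open interval of regular values. The corresponding level sets are finite and are permuted by $\sigma$, so they consist of periodic points of $B$. By Poncelet's theorem \cite{Tab}, if one billiard orbit tangent to a nondegenerate confocal conic is periodic, then so are all of them. Hence some $B^k$, $k\ge1$, is the identity on a set of positive measure, and by analyticity it is the identity everywhere. This is false for very short chords of $E$.

Thus $I$ has a constant value $a_0^2$ on the tangent lines of $K$. In other words, the square of the support function of $K$ at a unit vector $\nu$ equals $a_0^2\nu_1^2+(a_0^2-e^2)\nu_2^2$. As $K$ has positive width, $a_0>e$, and $\pl K$ is an ellipse confocal with $E$. If $e=0$, the theorem is proved. Assume from now on that $e>0$.

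\medskip
{\it Step 3: chords have no conjugate points.} Let $Y$ be the normal component, positive to the left, of the Jacobi field on a chord obtained by varying $s$ within its beam. Then $Y(0)=1$ and $Y(\tau)=-|P(v)-x'|\,\Delta'$. If $\pl K\ne E$, then $Y(\tau)>0$ on every chord, by (\ref{turn}). If $\pl K=E$, then $Y(\tau)=0$ and $Y'(\tau)=\Delta'<0$ on every chord. In both cases the number of zeros of $Y$ on $(0,\tau)$ is even. Since the zeros are simple and $\LL$ is connected, this number is the same for all chords.

Orient $\pl K$ counterclockwise. Let $k>0$ be its Euclidean curvature at $x$, and let $\varphi\in(0,\pi)$ be the angle from its tangent to $v$. When $x$ moves along $\pl K$ with unit speed and $v$ is fixed, $s$ changes at the rate $-\sin\varphi$ and $\varphi$ at the rate $-k$. Since $\pl K$ is a $g$-geodesic, $Y'(0)=k/\sin\varphi$.

Now fix $x$ and let $\varphi\to0$. The field $k^{-1}\sin\varphi\,Y$ is positive on a fixed initial interval, and converges in $C^1$ to the field $Y_0$ of Theorem~\ref{t scatt}(d). So for small $\varphi$ it has at most one zero on the chord, near $\tau_*$. The number of zeros is even, hence it is $0$. By Sturm's separation theorem, no chord contains a pair of conjugate points, endpoints included. Equivalently, with $\kappa$ the Gaussian curvature of $g$, on every chord
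\begin{equation}\label{index}
\int_0^\tau\big(\psi'^2-\kappa\psi^2\big)\,dt>0\qquad\text{if }\ \psi(0)=\psi(\tau)=0,\quad\psi\not\equiv0 .
\end{equation}

\medskip
{\it Step 4: the integral extends into the lens.} Let $SK$ be the unit tangent bundle of $(K,g)$. We identify a unit vector $\dot x$ with its momentum $p=n^2\dot x$, so that $|p|=n$. Let $X$ generate the geodesic flow $\phi_t$, and let $V$ generate the rotation of the fibers. The function $I$ is constant along straight lines and quadratic in $p$, so
$$
\beta:=XI=\tfrac12\,n^{-2}\,\nabla n^2\cdot\pl_pI
$$
is linear in $p$.

For $\zeta\in SK$ not tangent to $\pl K$, let $t(\zeta)$ be the time elapsed since its ray entered $K$, and put
$$
u(\zeta)=I(\zeta)-I(\phi_{-t(\zeta)}\zeta)=\int_{-t(\zeta)}^0\beta(\phi_t\zeta)\,dt .
$$
This function is smooth and $Xu=\beta$. It vanishes over $\pl K$, because $S$ preserves $I$.

We want to apply the Pestov identity \cite[\S4.3]{PSU}: for every $F\in C^\infty(SK)$ that vanishes over $\pl K$,
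\begin{equation}\label{Pestov}
\|VXF\|^2-\|XF\|^2=\|XVF\|^2-(\kappa VF,VF)
\end{equation}
in $L^2(SK)$. For this we must control $u$ near the set $G$ of unit vectors tangent to $\pl K$.

The set $G$ consists of two closed orbits. Let $\varrho$ be the distance to $G$ in a fixed Riemannian metric on the extended bundle. Since $I$ is constant on $G$, we have $\beta=O(\varrho)$. Since $G$ is invariant and $\tau$ is bounded, $\varrho$ changes by a bounded factor along each chord. At the entry point $\varrho$ is comparable to $\sin\varphi$. The implicit function theorem then gives $dt=O(1/\varrho)$ for the function $t(\zeta)$, and consequently
$$
u=O(\varrho),\qquad du=O(1).
$$
Let $\chi_\varepsilon=\chi(\varrho^2/\varepsilon^2)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. As $X$ is tangent to $G$, the smooth function $X\varrho^2$ is $O(\varrho^2)$. So $X\chi_\varepsilon=O(1)$, while $d\chi_\varepsilon$ and $d(X\chi_\varepsilon)$ are $O(1/\varepsilon)$, and all three vanish where $\varrho>\varepsilon$. Hence $F=\chi_\varepsilon u$, $dF$ and $VXF$ are bounded uniformly in $\varepsilon$, and so is $XVF=VXF+[X,V]F$. By dominated convergence, (\ref{Pestov}) holds for $F=u$.

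Its left side is $\|V\beta\|^2-\|\beta\|^2=0$, because $\beta$ is linear in $p$. By Santal\'o's formula, its right side is the integral over $\LL$ of the expression in (\ref{index}) with $\psi=Vu$. This function vanishes at both ends of each chord. Therefore $Vu=0$. Thus $u=u(x)$ is a function on $K$, it vanishes on $\pl K$, and $I-u$ is constant along chords.

\medskip
{\it Step 5: separation of variables.} Introduce elliptic coordinates by $x_1=e\cosh\xi\cos\eta$, $x_2=e\sinh\xi\sin\eta$. Then
$$
g=q\,(d\xi^2+d\eta^2),\qquad q=n^2e^2(\cosh^2\xi-\cos^2\eta),\qquad I=p_\eta^2+e^2|p|^2\cos^2\eta .
$$
After a change of time, rays are the orbits of the Hamiltonian $\frac12(p_\xi^2+p_\eta^2-q)$ on its zero level. By Step 4, the quantity $p_\eta^2+W$ is conserved in $K$, where $W=e^2n^2\cos^2\eta-u$. Its time derivative is $p_\xi\,\pl_\xi W+p_\eta\,\pl_\eta(q+W)$. So, for $\xi>0$, the function $W$ depends only on $\eta$ and $q+W$ only on $\xi$. The boundary of $K$ is a curve $\xi={\rm const}$, and on it $W=e^2\cos^2\eta$. Therefore in the whole plane
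$$
q=U(\xi)-e^2\cos^2\eta ,
$$
where $U$ is continuous and coincides outside the lens with $U_0(\xi)=e^2\cosh^2\xi$. Taking $\eta=0$ shows that $U\ge e^2$. We extend $U$ to an even function and from now on use the chart $\xi\in\R$, $0<\eta<\pi$. The ellipse $E$ is given there by $\xi=\pm\xi_E$, with $\xi_E>0$.

Fix $c\in(0,e^2)$ and consider the rays that arrive from $\xi=+\infty$ with $I=c$. Their incoming lines cross the segment between the foci, so they belong to $\LL$. Along these rays
$$
\dot\xi=-\sqrt{U(\xi)-c},\qquad \dot\eta^2=c-e^2\cos^2\eta .
$$
Thus $\eta$ oscillates about $\pi/2$. If $2\Pi(c)$ is its least period, then $\eta(t+\Pi)=\pi-\eta(t)$. The ray comes from $\xi=+\infty$ in finite time, and every initial phase of the oscillation occurs.

If $\eta_0$ is the initial value, then $v=-(\cos\eta_0,\sin\eta_0)$. The focus $Av$ is then the point $\xi=-\xi_E$, $\eta=\pi-\eta_0$. Since the ray hits this point for every initial phase, its time of flight
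$$
\Phi(c)=\int_{-\xi_E}^{\infty}\frac{d\xi}{\sqrt{U(\xi)-c}}
$$
is an odd multiple of $\Pi(c)$. In the absence of the lens, a straight line goes from $(+\infty,\eta_0)$ to $(-\infty,\pi-\eta_0)$. So
$$
\Phi_0(c)=\int_{-\infty}^{\infty}\frac{d\xi}{\sqrt{U_0(\xi)-c}}
$$
is an odd multiple of $\Pi(c)$ too. By continuity, $\Phi/\Phi_0$ is constant on $(0,e^2)$ and equals a ratio of two odd integers. Both integrals are analytic for $c<e^2$, so the ratio keeps this value for all $c<e^2$. But as $c\to-\infty$,
$$
\sqrt{|c|}\,\Phi(c)=\tfrac12\log|c|+O(1),\qquad \sqrt{|c|}\,\Phi_0(c)=\log|c|+O(1).
$$
The ratio is therefore $1/2$, a contradiction. Hence $e=0$.
\end{proof}

\section{Uniqueness of the refractive index}

\begin{theorem}\label{t main}
Up to translation and scaling, every perfect lens in $\R^d$, $d\ge2$, is the Luneburg lens of some focal distance $f\ge1$.
\end{theorem}

\begin{proof}
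By Theorem~\ref{t ball}, the rays enter and leave the lens exactly as they do in a Luneburg lens. Their lengths could still exceed Luneburg's by a constant, if the grazing rays made extra turns around the surface. We first exclude such turns, and then compare phase volumes.

Let $K$ be the unit ball and $P(v)=fv$. The map $\sigma$ rotates a line at distance $L$ from the origin by the angle $\arcsin(L/f)$, in the plane through the line and the origin, and in the sense of the motion. So the exit point of a ray is obtained from its entry point by the rotation through $\Theta(L)$ in this plane. By (\ref{time}),
$$
\tau=2\sqrt{1-L^2}-\sqrt{f^2-L^2}+C .
$$
The derivative of this function is $L\Theta'(L)$. By Theorem~\ref{t scatt}(d), its value at $L=1$ is the length of a great circle arc that advances by $\delta$ modulo $2\pi$. Thus, for an integer $m\ge0$,
\begin{equation}\label{tau}
\tau_*=\delta+2\pi m,\qquad \tau=\tau_f(L)+2\pi m,\qquad \tau_f(L):=L\Theta(L)+\int_L^1\Theta(t)\,dt .
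\end{equation}

\medskip
{\it Step 1: $m=0$.} For $d=2$ this follows from (\ref{turn}), since $\tau_*=|\Delta(s_\pm)|\le\pi$. Let $d\ge3$ and suppose that $m\ge1$.

Glue two copies of $(K,g)$ along the boundary. The result is a sphere $S^d$, and its metric is of class $C^2$ because $\pl K$ is totally geodesic. This regularity is enough for Morse theory, since the energy of broken geodesics is then a $C^2$ function. We use the following facts \cite{Mil}. If two points are not conjugate along any geodesic, the space of paths between them has the homotopy type of a cell complex with one cell of dimension $i$ for each geodesic of index $i$. For $S^d$ this space has
\begin{equation}\label{homology}
H_{d-2}=0,\qquad H_{d-1}={\mathbb Z}.
\end{equation}

Fix $x\in\pl K$ and a great circle through $x$. Choose $y$ on this circle at an angular distance $\theta\in(0,\delta)$ from $x$, so that $y$ is not conjugate to $x$ along any arc of the circle. This excludes only countably many $\theta$. The geodesics from $x$ to $y$ are of two kinds.

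Those of the first kind are transversal to $\pl K$. Such a geodesic is a chain of $k$ chords with the same $L$, lying alternately in the two copies of $K$. It advances by the angle $k\Theta(L)$ along a great circle. As $\Theta(L)\in(\delta,\pi]$ for $L<1$, we must have $k\ge2$.

Write $L=\sin\alpha$, where $\alpha$ is the angle of incidence. The function $\pi-\Theta=2\alpha-\arcsin(f^{-1}\sin\alpha)$ is smooth and odd in $\alpha$, and its derivative is at least $1$. So the map from the initial direction to the endpoint is a local diffeomorphism for single chords, and also for chains whose endpoint is not $\pm x$. Hence the endpoints of such chords and chains are not conjugate.

In particular, all chords have the same index. Grazing chords converge to a great circle arc of length $\tau_*>2\pi$, whose index is at least $2(d-2)$. The index is lower semicontinuous, so every chord has index at least $2(d-2)$. Each geodesic of the first kind therefore has index at least $4(d-2)\ge d$.

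The geodesics of the second kind are the arcs $\gamma_0,\gamma_1,\gamma_2,\dots$ of our great circle, of lengths $\theta,\ 2\pi-\theta,\ 2\pi+\theta,\dots$ Their Jacobi fields split into parts tangent and normal to $\pl K$. The tangent part contributes $j(d-2)$ to the index of $\gamma_j$, which is at least $d$ for $j\ge3$. For $j\le2$ the length is less than $\tau_*$, so the normal part contributes nothing, by Theorem~\ref{t scatt}(d).

Thus in dimensions below $d$ the complex has one cell of dimension $0$, one of dimension $d-2$, at most one of dimension $d-1$, and no others. The cell of dimension $d-2$ is a cycle, and by (\ref{homology}) it is a boundary. But then there is no non-zero cycle in dimension $d-1$, contrary to (\ref{homology}). Hence $m=0$.

\medskip
{\it Step 2: Luneburg's chords are shortest.} Let $\gamma$ be a smooth curve in the unit ball whose endpoints lie on the unit sphere at the angular distance $\Theta(L)$. Let $M$ be the minimum of $\rho(|x|)$ on $\gamma$, and let $d\vartheta$ be the length element of the radial projection of $\gamma$ to the sphere. By the Cauchy--Schwarz inequality,
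$$
n_f\,ds=\rho\sqrt{d\vartheta^2+dr^2/r^2}\ \ge\ M\,d\vartheta+\sqrt{\rho^2-M^2}\,\frac{|dr|}{r}.
$$
Integrating (\ref{Abel}) in $L$ gives $2\int_{\rho>M}\sqrt{\rho^2-M^2}\,dr/r=\int_M^1\Theta(t)\,dt$. Since $\Theta$ decreases, we obtain
\begin{equation}\label{shortest}
\int_\gamma n_f\,ds\ \ge\ M\Theta(L)+\int_M^1\Theta(t)\,dt\ =\ \tau_f(L)+\int_M^L\big(\Theta(t)-\Theta(L)\big)\,dt\ \ge\ \tau_f(L).
\end{equation}
On a chord of the Luneburg lens, conservation of angular momentum gives $M=L$ and equality throughout. So its optical length is $\tau_f(L)$.

\medskip
{\it Step 3: the phase volume.} The chords $\gamma_l$, $l\in\LL$, of our lens fill its phase space up to a set of measure zero. As $n=1$ on $\pl K$, Santal\'o's formula states that for every continuous $F$ on $K$
\begin{equation}\label{Santalo}
|S^{d-1}|\int_KF\,n^d\,dx=\int_\LL\Big(\int_{\gamma_l}F\,n\,ds\Big)\,d\mu(l),
\end{equation}
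where $\mu$ is the standard measure on oriented lines. The same formula holds for the Luneburg lens and its chords. By (\ref{tau}) and Steps 1 and 2, corresponding chords of the two lenses have the same optical length. Taking $F=1$, we find
$$
\int_Kn^d\,dx=\int_Kn_f^d\,dx .
$$
Now take $F=n_f/n$ in (\ref{Santalo}) and apply (\ref{shortest}) to each chord $\gamma_l$. This gives
$$
\int_Kn_f\,n^{d-1}\,dx\ \ge\ \int_Kn^d\,dx\ =\ \int_K\Big(\frac1d\,n_f^d+\frac{d-1}d\,n^d\Big)\,dx .
$$
By the inequality of arithmetic and geometric means, the last integrand is at least $n_f\,n^{d-1}$, with equality only where $n=n_f$. Hence $n=n_f$ everywhere.
\end{proof}

\begin{remark}
\rm Theorem~\ref{t main} does not hold as stated in the two wider classes mentioned in the introduction. The pullback of Luneburg's metric by a diffeomorphism of the ball that is the identity near the boundary is a perfect anisotropic medium. Morgan's shells \cite{Mor} give other perfect spherically symmetric indices, which trap light. Neither construction changes the shape of the lens.
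\end{remark}

\end{document}
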